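\documentclass[a4paper,12pt,twoside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{\indent\bf Theorem}[section]
\newtheorem{lem}[thm]{\indent\bf Lemma}
\newtheorem{prop}[thm]{\indent\bf Proposition}
\newtheorem{cor}[thm]{\indent\bf Corollary}
\theoremstyle{definition}
\newtheorem{rem}{\indent\it Remark}[section]
\numberwithin{equation}{section}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\PP{\mathbb{P}^1}
\def\O{\mathcal{O}}
\def\u{\mathbf{u}}
\def\inn{\mathrm{in}}
\def\out{\mathrm{out}}

\begin{document}
\title[$q$-Schlesinger transcendents]{Boutroux ansatz for the $q$-Schlesinger transcendents of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
For the connection preserving deformations of a Fuchsian $q$-difference system of any rank and degree with generic local data, we find the asymptotics of every solution in every lattice direction. The connection matrix determines a unique piecewise linear analogue of the Boutroux curve, whose vertices have algebraic coordinates. Away from its poles the solution is, to any exponential order, a rational function of finitely many elementary sequences attached to this curve. The vertices are rational for the fourth $q$-Painlev\'e equation, and may be irrational for the $q$-Garnier system.
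\end{abstract}
\maketitle
\allowdisplaybreaks

\section{Introduction}\label{sc1}

Let $0<|q|<1$. The linear system
\begin{equation}\label{1.1}
Y(qz)=A(z)Y(z),\qquad A(z)=A^{(0)}+A^{(1)}z+\cdots+A^{(d)}z^d,
\end{equation}
of rank $n\ge2$ has a lattice of Schlesinger transformations $A\mapsto A_m$. They multiply the local data by powers of $q$ and preserve Birkhoff's connection matrix \cite{Bi}. We call the function $m\mapsto A_m$ a \emph{$q$-Schlesinger transcendent}. For $n=2$ it solves the $q$-Garnier system \cite{Sa}, which for $d=2$ is the sixth $q$-Painlev\'e equation \cite{JS}. A symmetric case with $n=2$, $d=3$ gives the fourth $q$-Painlev\'e equation \cite{JR}
\begin{equation*}\tag*{$q$P$_{\mathrm{IV}}$}
f_j(qt)=\mathsf a_j\mathsf a_{j+1}f_{j+1}\,
\frac{1+\mathsf a_{j+2}f_{j+2}(1+\mathsf a_jf_j)}{1+\mathsf a_jf_j(1+\mathsf a_{j+1}f_{j+1})}
\qquad (j\in\Z/3\Z),
\end{equation*}
where $f_0f_1f_2=t^2$ and $\mathsf a_0\mathsf a_1\mathsf a_2=q$.

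Near an irregular singular point the differential Painlev\'e transcendents obey the Boutroux ansatz \cite{Bo}, \cite{Ki}. The Boutroux equations select a spectral curve, and local solutions at the turning points convert the monodromy data into an asymptotic formula. For P$_{\mathrm{IV}}$ this was announced by Kapaev \cite{Ka} and proved by Shimomura \cite{Sh}.

In the $q$-difference case particular systems have been treated. For the sixth equation, Mano \cite{Man} found two-parameter asymptotics, and Roffelsen \cite{Ro} obtained convergent expansions and connection formulas by factorising the connection matrix as in \cite{ORS}. Gavrylenko \cite{Ga} dealt with $q$-Painlev\'e III$_3$. Systems of degree one and higher rank are studied in \cite{LTX}, \cite{Ma}. Joshi and Roffelsen \cite{JR} set up the Riemann--Hilbert problem for $q$P$_{\mathrm{IV}}$ and proposed its asymptotic analysis, and a symmetric solution is treated in \cite{Sym}. We know of no result for general $(n,d)$, nor of one covering all solutions of a $q$-Garnier system with $d\ge3$. One obstacle is that a factorisation into Fuchsian pieces needs certain vector bundles on $\C^*/q^{\Z}$ to be semistable. When they are not, or when the exponents move apart, a substitute for the Boutroux equations is required.

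We give such a substitute, and use it to treat all $n$ and $d$, all lattice directions and all connection matrices. It is an equation of motion for a filtration of the space of solutions of \eqref{1.1}: the graded pieces are semistable, and the acceleration of each weight is minus the corresponding slope.

Several ideas are borrowed. The description of $q$-difference equations by bundles on an elliptic curve is found in \cite{BG}. Bundles with two anti-Harder--Narasimhan filtrations, which occur at our vertices, appear in the Riemann--Hilbert correspondence of Kontsevich and Soibelman (see \cite{Mo}). Buildings were brought into WKB analysis in \cite{KNPS}, and convexity on spaces of filtrations is developed in \cite{Co}. The scheme of $g$-function, local solutions and small jumps is that of Deift and Zhou \cite{DZ}.

Section \ref{sc2} contains the statements, and Section \ref{sc3} reformulates the transformations in terms of bundles on $\PP$. Local solutions are constructed in Section \ref{sc4} and assembled in Section \ref{sc5}. Section \ref{sc6} derives the main results from the solvability of the Boutroux equations, which is proved independently in Section \ref{sc7}.

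Our notation is as follows.

(1) $\pi:\C^*\to E=\C^*/q^{\Z}$ is the projection, and $\mathcal K\subset\mathcal M$ are the fields of meromorphic functions on $E$ and on $\C^*$.

(2) $\rho(z)=\ln|z|/\ln|q|$ and $N=n!$.

(3) $\mu(G)=\deg G/\mathrm{rank}\,G$ is the slope of a bundle $G$ on $E$.

(4) $f\ll g$ means $f=O(|g|)$, and $c$ denotes small positive constants.

\section{Results}\label{sc2}

Suppose that $A^{(0)}$ and $A^{(d)}$ are invertible, with eigenvalues $\theta_i$ and $\kappa_i$ $(1\le i\le n)$. Let $a_j$ be the distinct zeros of $\det A$, and $\nu_j$ their multiplicities. We impose two genericity conditions on these local data.

\smallskip
(A1) The $\theta_i$ are distinct modulo $q^{\Z}$, and so are the $\kappa_i$ and the $a_j$.

(A2) There is no relation $\prod_{i\in I}\theta_i\in(-1)^{rd}\prod_{i\in I'}\kappa_i\prod_ja_j^{\nu'_j}\cdot q^{\Z}$ with $0<r=|I|=|I'|<n$, $0\le\nu'_j\le\nu_j$ and $\sum\nu'_j=rd$.
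\smallskip

Nothing else is assumed about $A$. Let $\mathbb L$ be the lattice of integer vectors $m=(m_j;m^0_i;m^\infty_i)$ with $\sum m_i^0=\sum m_i^\infty+\sum\nu_jm_j$. The \emph{Schlesinger transform} $A_m$ is a polynomial of degree $d$ of the form $R(qz)A(z)R(z)^{-1}$, with $R$ rational, whose local data are $q^{m_j}a_j$, $q^{m_i^0}\theta_i$, $q^{m_i^\infty}\kappa_i$. It is unique up to conjugation by a constant matrix. It may fail to exist, and then $m$ is a pole of the transcendent.

Fix a direction $\u=(\alpha_j;\beta_i;\gamma_i)\in\mathbb L$. We study
$$
m=k\u+b,\qquad k\in N\Z,\quad k\to+\infty,
$$
with a bounded offset $b\in\mathbb L$, which also accounts for the other residues of $k$. Call $m$ \emph{$C$-tame} if $A_m$ exists and has a representative with all coefficients of modulus at most $e^{Ck}$. Restricting to tame points corresponds to removing discs around the poles in \cite{Sh}.

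\subsection{Connection data and Boutroux equations}

By (A1) there are matrices $e^0(z)$ and $e^\infty(z)$, holomorphic and invertible near $0$ and $\infty$ respectively, such that
$$
A(z)e^0(z)=e^0(qz)\,\mathrm{diag}(\theta_i),\qquad
A(z)e^\infty(z)=e^\infty(qz)\,\mathrm{diag}(\kappa_iz^d),
$$
and \eqref{1.1} has a solution $Y\in GL_n(\mathcal M)$ (see \cite{Bi}, \cite{Sau}). We write $Y_m=RY$ for the corresponding solution of the transformed system. The columns of $\Phi^0=Y^{-1}e^0$ and $\Phi^\infty=Y^{-1}e^\infty$ satisfy
\begin{equation}\label{2.1}
\Phi_i^0(qz)=\theta_i^{-1}\Phi^0_i(z),\qquad
\Phi_i^\infty(qz)=\kappa_i^{-1}z^{-d}\Phi^\infty_i(z).
\end{equation}
Their $\O$-spans in $\mathcal M^n$ therefore descend to bundles $F^0$ and $F^\infty$ on $E$, both with generic fibre $W=\mathcal K^n$. Each is a sum of $n$ non-isomorphic line bundles, of degree $0$ and $-d$ respectively. We call the generic fibres of the summands the \emph{eigenlines} at $0$ and $\infty$.

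Birkhoff's connection matrix $(\Phi^0)^{-1}\Phi^\infty$ is holomorphic on $\C^*$. Thus $F^\infty\subset F^0$, and the quotient has length $\nu_j$ at $\pi(a_j)$ and vanishes elsewhere. For $s\in\R$ define $F^\infty\subset F_s\subset F^0$ by
$$
F_s=F^\infty\ \text{at $\pi(a_j)$ if $s<\alpha_j$},\qquad
F_s=F^0\ \text{at $\pi(a_j)$ if $s\ge\alpha_j$}.
$$

A \emph{filtration} of $W$ is a function $g:W\setminus\{0\}\to\R$ given in some basis $w_1,\dots,w_n$ by $g(\sum\varphi_iw_i)=\min\{y_i\,|\,\varphi_i\ne0\}$. Such a basis \emph{splits} $g$, the $y_i$ are the \emph{weights}, and the subspaces $\{g\ge y\}\cup\{0\}$ form the \emph{flag} of $g$. A bundle with generic fibre $W$ induces a subquotient bundle on each graded piece of the flag.

A family of filtrations $(g_s)_{s\in\R}$ is a \emph{Boutroux path} if there are break points $s_1<\dots<s_L$, including all $\alpha_j$ and dividing $\R$ into open intervals $I_0,\dots,I_L$, with the following properties.

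\smallskip
(B1) Near each point of $\R$ one basis splits all $g_s$, with weights $y_i(s)$ of class $C^1$.

(B2) On each $I_l$ the flag is constant. Every graded piece $G$ of $F_s$ is semistable, and its weight satisfies $y''=-\mu(G)$.

(B3) On $I_L$ the eigenlines at $0$ split $g_s$, with $y_i'=\beta_i$. On $I_0$ the eigenlines at $\infty$ split $g_s$, with $y_i'=\gamma_i+ds$.
\smallskip

The graphs of the functions $v_i=y_i'$ form a piecewise linear curve, which takes the place of the spectral curve. The existence of the single-valued primitives $y_i$ corresponds to the vanishing of the real periods in the classical Boutroux equations.

\begin{thm}\label{thm2.1}
For every $A$ and every $\u$ there exists a Boutroux path, and it is unique up to an additive constant. Under the normalisation $\sum y_i(0)=0$ the weights are piecewise quadratic polynomials with algebraic coefficients and algebraic break points.
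\end{thm}

\subsection{Asymptotic representation}

For $1\le l\le L$ let $w^{(l)}$ be a basis as in (B1) at $s_l$. It splits $g_s$ on $I_{l-1}\cup\{s_l\}\cup I_l$. Let $w^{(0)}$ and $w^{(L+1)}$ be bases along the eigenlines at $\infty$ and $0$, to be used on $I_0$ and $I_L$. Choose a finite set $S\subset E$ such that $\Phi^0$, $\Phi^\infty$ and the matrices $w^{(l)}$ are holomorphic and invertible off $\pi^{-1}(S)$. Remove from $E$ arbitrarily small discs around $S$, and let $D\subset\C^*$ be the preimage of the rest.

\begin{thm}\label{thm2.2}
$(1)$ There are constants $C_0$, $B_0$ with the following property. For every large $k\in N\Z$ some point $k\u+b$ with $|b|\le B_0$ is $C_0$-tame, where only the components $b_i^\infty$ of $b$ may be nonzero.

$(2)$ Given $b$, $C$ and $T$, there is $C'$ with the following property. Let $k$ be large, and let $A_m$, $m=k\u+b$, have coefficients at most $e^{Ck}$. Then, after multiplying $Y_m$ by a constant scalar, the matrix
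$$
\bigl(|q|^{-k^2y_1(s)}Y_m(z)w_1(z),\ \dots,\ |q|^{-k^2y_n(s)}Y_m(z)w_n(z)\bigr)
$$
and its inverse are at most $e^{C'k}$ for $z\in D$ with $s=\rho(z)/k\in[-T,T]$. Here $w$ is any of the bases $w^{(l)}$ in use at $s$.
\end{thm}

In particular, if $s$ and $s'=s+j/k$ lie in one interval $I_l$, the singular values of $A_m(q^{j-1}z)\cdots A_m(z)$ are $|q|^{k^2(y_i(s')-y_i(s))+O(k)}$. So the $v_i$ are the limiting Lyapunov exponents of the system. The transcendent itself is given by the next theorem.

\begin{thm}\label{thm2.3}
There exist a real algebraic vector $\xi=(1,\xi_1,\dots,\xi_h)$, a finite set $\Lambda\subset\C^*$, and finitely many integral quadratic forms $Q$ and integral linear forms $\epsilon$, all vanishing at $\xi$, for which the following holds. Put $p=(k,\lfloor k\xi_1\rfloor,\dots,\lfloor k\xi_h\rfloor)$, and consider the sequences
\begin{equation}\label{2.2}
p_i,\qquad \lambda^{p_i}\quad(\lambda\in\Lambda),\qquad q^{Q(p)}.
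\end{equation}
Let $b$, $C$ and $M$ be arbitrary. At the $C$-tame points $m=k\u+b$, a representative of $A_m$ with diagonal leading coefficient satisfies
$$
A_m(z)=\mathcal A(z)+O(e^{-Mk})\qquad(k\to\infty)
$$
coefficientwise, where the coefficients of $\mathcal A$ are rational functions of the sequences \eqref{2.2}. These rational functions depend only on $b$, $C$, $M$ and the bounded integers $\epsilon(p)$.
\end{thm}

\begin{rem}\label{rem2.1}
All these quantities are read off from the connection data. The $\xi_i$ are the numbers $s_l/N$, $y_i(s_l)$, $y_i'(s_l)$ and the constant terms of the weights on $I_0$ and $I_L$. The set $\Lambda$ consists of $q$, representatives of $S$, and the eigenvalues of the matrices $C_e$ in \eqref{4.2}, which classify the semistable pieces. The matrix $\mathcal A$ is computed from the finite linear system \eqref{6.1}. We make no claim of convergence as $M\to\infty$.
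\end{rem}

\begin{rem}\label{rem2.2}
Since $Q(\xi)=0$, we have $Q(p)=-k\sum_i\partial_iQ(\xi)\{k\xi_i\}+O(1)$, where $\{\cdot\}$ is the fractional part. These quasi-periodic exponents are the counterpart of the phase of the elliptic function. If $\xi$ is rational, then on each residue class of $k$ modulo a suitable integer $p$ and $Q(p)$ are affine in $k$ and $\epsilon(p)$ is constant. In that case only $k$ and pure exponentials remain.
\end{rem}

\subsection{Two systems of rank two}

The Lax matrix of $q$P$_{\mathrm{IV}}$ in \cite{JR} has $\theta_{1,2}=\pm i$, $\kappa_{1,2}=iq\mathsf a_0^2\mathsf a_2t^{\pm1}$ and zeros $\pm1/\mathsf a_0$, $\pm\mathsf a_1/q$, $\pm1/q$. Up to diagonal conjugation it is birationally equivalent to $(f_0,f_1,f_2)$. The step $t\mapsto qt$ is the direction $\alpha=0$, $\beta=0$, $\gamma=(1,-1)$.

\begin{cor}\label{cor2.4}
Suppose that $t_0^2$, $\pm\mathsf a_j$, $\pm t_0\mathsf a_j$ and $\pm t_0/\mathsf a_j$ are not in $q^{\Z}$. Consider any solution of $q\mathrm P_{\mathrm{IV}}$ along $t=q^kt_0$, or along $t=q^{-k}t_0$, as $k\to+\infty$. For some $C_0$ the $C_0$-tame values of $k$ have bounded gaps. There are an integer $N'$ and finitely many $\lambda\in\C^*$ such that, for all $C$ and $M$, at the $C$-tame $k$ of each residue class modulo $N'$ the Lax matrix is, up to diagonal conjugation and $O(e^{-Mk})$, a rational function of $k$ and the $\lambda^k$.
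\end{cor}

For the same size of matrix, another direction leads to irrational vertices.

\begin{prop}\label{prop2.5}
Let $n=2$, $d=3$, with six simple zeros, and let $\alpha=(0,0,0,2,2,4)$, $\beta=(4,4)$, $\gamma=(0,0)$. There are systems satisfying $(\mathrm A1)$ and $(\mathrm A2)$ whose Boutroux path has two distinct weights exactly on the interval
$$
2\sqrt3-4<s<4\sqrt3-4 .
$$
For $0<s<2$ the two Lyapunov exponents differ by $|8-4\sqrt3-s|$.
\end{prop}

\section{Basic facts}\label{sc3}

\subsection{Bundles on the sphere}

For $m\in\mathbb L$ define a vector bundle $V_m$ on $\PP$ as follows. On $\C^*$ it is the subsheaf of $\mathcal M^n$ equal to $\pi^*F^\infty$ at the points $q^ia_j$ with $i\le m_j$, and to $\pi^*F^0$ elsewhere. At $0$ and $\infty$ it has the frames $(z^{-m_i^0}\Phi_i^0)_i$ and $(z^{-m_i^\infty}\Phi_i^\infty)_i$. This definition makes sense for any integer vector $m$.

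The functional equations show that $e^0$ is holomorphic and invertible off the points $q^ia_j$ with $i\le0$, and $e^\infty$ off those with $i\ge1$. Hence $Y^{-1}$ is a global frame of $V_0$. It follows that $m\in\mathbb L$ means $\deg V_m=0$.

\begin{lem}\label{lem3.1}
The transform $A_m$ exists if and only if $V_m$ is trivial. Its representatives come from the global frames $Z$ of $V_m$ by $Y_m=Z^{-1}$ and $A_m(z)=Z(qz)^{-1}Z(z)$.
\end{lem}

\begin{proof}
Let $Z$ be a frame. Then $R=Z^{-1}Y^{-1}$ is meromorphic on $\PP$, hence rational. As $F^\infty\subset F^0$, the matrix $Z(qz)^{-1}Z(z)$ is holomorphic on $\C^*$, and its determinant vanishes only at the points $q^{m_j}a_j$, to order $\nu_j$. Its behaviour at $0$ and $\infty$ follows from \eqref{2.1}.

Conversely, apply the construction of $V_0$ to $A_m$ and $RY$. A rational $R$ does not change $F^0$ and $F^\infty$, and by (A1) it changes $\Phi_i^0$ and $\Phi^\infty_i$ only by monomials, whose degrees are fixed by the new exponents. The resulting trivial bundle is thus $V_m$.
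\end{proof}

For a subspace $W'\subset W$ write $\deg_FW'$ for the degree of the subbundle of $F$ with generic fibre $W'$.

\begin{lem}\label{lem3.2}
If $0<r=\dim W'<n$, then the integers $\deg_{F^0}W'$ and $\deg_{F^\infty}W'+rd$ are nonpositive and not both zero.
\end{lem}

\begin{proof}
They are nonpositive by semistability. If both vanish, $W'$ is a sum of eigenlines at $0$ and also at $\infty$. Then $\bigwedge_{i\in I'}\Phi_i^\infty=\varphi\bigwedge_{i\in I}\Phi_i^0$, where $\varphi$ is holomorphic on $\C^*$ and vanishes only on the sets $a_jq^{\Z}$, to orders $\nu_j'\le\nu_j$. By \eqref{2.1},
$\varphi(qz)=(\prod_I\theta_i/\prod_{I'}\kappa_i)z^{-rd}\varphi(z)$.
Comparing $\varphi$ with a product of theta functions gives a relation excluded by (A2).
\end{proof}

\subsection{Small jumps}

For a matrix function on a circle centred at $0$, let $\|\cdot\|$ be the sum of the norms of its Fourier coefficients. If the function is holomorphic on a collar of fixed logarithmic width, this norm is bounded by a constant times its supremum on the collar.

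\begin{lem}\label{lem3.3}
Let matrices $J_i$ be given on circles $|z|=r_i$, where the $r_i$ are finite in number or decrease to $0$. Suppose that $\delta=\sum\|J_i-I\|\le1/4$. Then there is $X$, holomorphic and invertible off the closure of the union of the circles, with $X_{\inn}=J_iX_{\out}$, $X(\infty)=I$ and $|X-I|\le2\delta$. It satisfies
\begin{equation}\label{3.1}
X(z)=I+\sum_i\frac1{2\pi\sqrt{-1}}\int_{|t|=r_i}\frac{(J_i(t)-I)X_{\out}(t)}{t-z}\,dt .
\end{equation}
\end{lem}

\begin{proof}
Each Cauchy integral has norm at most $1$ as a map to functions on any concentric circle, including either side of its own. So \eqref{3.1} is solved by a Neumann series.
\end{proof}

If $\Xi$ is a piecewise holomorphic frame and $J_i=\Xi_{\inn}^{-1}\Xi_{\out}$, then $\Xi X$ has no jumps.

\section{Edges, vertices, local solutions}\label{sc4}

In Sections \ref{sc4} and \ref{sc5} we fix a Boutroux path, an offset $b$ and a number $T\ge\max|s_l|+2$, and we let $k$ be large. Choose $\eta\in\R$ and shrink the discs around $S$ so that $D$ contains collars of fixed width around all circles $\rho(z)\in\eta+\Z$. Estimates on such circles are always meant on the collars.

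For $z\in D$ with $s=\rho(z)/k\in[-T,T]$ define a norm on $\C^n$ by
$$
\Bigl\|\sum\varphi_iw_i(z)\Bigr\|_z=\max_i|\varphi_i|\,|q|^{k^2y_i(s)},
$$
where $w=w^{(l)}$ is in use at $s$. Two such bases split the same filtration, and their transition matrices are bounded on $D$. So they give the same norm up to bounded factors. A matrix $Z(z)$ is \emph{balanced with constant $C$} on a set if there
$$
e^{-Ck}|f|\le\|Z(z)f\|_z\le e^{Ck}|f|\qquad(f\in\C^n).
$$
Theorem \ref{thm2.2} (2) says that a multiple of $Y_m^{-1}$ is balanced on $D$. Here and below only the range $|\rho(z)|\le Tk$ is meant.

Let the basis be divided into groups which are ordered by weight. Call $U$ \emph{unipotent} if $U-I$ maps each group into the span of the groups of greater weight. If $U$ is bounded, then
\begin{equation}\label{4.1}
\|U-I\|_z\ll|q|^{k^2\Delta(s)},
\end{equation}
where $\Delta(s)$ is the least difference between weights of different groups. A filtered bundle splits holomorphically near a closed annulus. On such an annulus it is therefore the image of its graded bundle under a meromorphic unipotent matrix. For the bundles below this matrix is holomorphic off $\pi^{-1}(S)$.

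\subsection{Edges}

An \emph{edge} $e$ is a graded piece $G_e$ over some $I_l$. Let $y_e$ be its weight and $\mu_e$ its slope. The pull-back of $G_e$ to $\C^*/q^{N\Z}$ is semistable of integral slope $N\mu_e$. A semistable bundle of degree zero on an elliptic curve is defined by a constant multiplier \cite{At}, \cite{BG}. Hence $\pi^*G_e$ has a holomorphic frame $\Phi_e$ with $\Phi_e(q^N\zeta)=\Phi_e(\zeta)\zeta^{N\mu_e}C_e$, where $C_e$ is constant. Iteration gives
\begin{equation}\label{4.2}
\Phi_e(q^{Nj}\zeta)=\Phi_e(\zeta)\,\zeta^{N\mu_ej}\,q^{N^2\mu_ej(j-1)/2}\,C_e^{\,j}\qquad(j\in\Z).
\end{equation}
Over $I_0$ and $I_L$ we take for the columns of $\Phi_e$ the classes of the $\Phi_i^\infty$ and $\Phi^0_i$. By \eqref{4.2}, in any of our bases,
\begin{equation}\label{4.3}
\bigl(|q|^{-\mu_e\rho(\zeta)^2/2}\Phi_e(\zeta)\bigr)^{\pm1}\ll e^{O(|\rho(\zeta)|)}\qquad(\zeta\in D).
\end{equation}

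\subsection{Vertices}

At the break point $s_l$ put
$$
c_l=N\lfloor ks_l/N\rfloor,\qquad \zeta=\zeta_l=q^{-c_l}z .
$$
This change of variable does not affect objects defined on $E$. A \emph{vertex} $x$ at $s_l$ is a value $(y_x,v_x)$ of $(y_i(s_l),y_i'(s_l))$. Let $W_x$ be the span of the vectors of $w^{(l)}$ with this value.

On either side of $s_l$ the spaces $W_x$ are ordered by weight. So $F_{s_l\pm0}$ induces a subquotient bundle $G_x^\pm$ with generic fibre $W_x$. It is filtered by the edges that reach $x$ from this side. If $e$, $e'$ are two of them and $y_e>y_{e'}$, then
\begin{equation}\label{4.4}
y_e-y_{e'}=\tfrac12(\mu_{e'}-\mu_e)(s-s_l)^2,\qquad\text{so that}\quad \mu_{e'}>\mu_e .
\end{equation}
Let $\Phi_x^\pm$ be the direct sum of their frames $\Phi_e$, regarded as a meromorphic frame of $W_x\otimes\mathcal M$ by means of $w^{(l)}$. Let $V_x$ be the bundle on $\C^*$ equal to $\pi^*G_x^-$ for $\rho(\zeta)\le\eta$ and to $\pi^*G_x^+$ for $\rho(\zeta)\ge\eta$. It does not depend on $k$.

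\begin{lem}\label{lem4.1}
For any $M'\ge1$ and any integral diagonal matrices $\varepsilon^\pm$, the bundle $V_x$ has a meromorphic frame $\Psi_x$ which is a holomorphic frame off a finite subset of $\C^*$ and satisfies
$$
\Psi_x=\Phi_x^\pm\,\zeta^{\varepsilon^\pm}\bigl(I+O(\zeta^{\pm M'})\bigr)
\qquad\text{as $\zeta^{\pm1}\to0$, $\zeta\in D$}.
$$
\end{lem}

\begin{proof}
Let $\mathcal R_j$ be the annulus $Nj\le\rho(\zeta)-\eta\le N(j+1)$. Choose on $\mathcal R_0$ a unipotent $U$ carrying $\bigoplus\pi^*G_e$ onto $\pi^*G^+_x$. For $j\ge0$,
$$
U(q^{-Nj}\zeta)\Phi_x^+(\zeta)=\Phi_x^+(\zeta)u_j(\zeta)
$$
is a frame of $V_x$ on $\mathcal R_j$. By \eqref{4.3} and \eqref{4.4}, $u_j-I\ll|q|^{cj^2}$ on $D\cap\mathcal R_j$. Apply Lemma \ref{lem3.3} to the circles with large $j$. We get a holomorphic frame $\Phi_x^+u_jX$ of $V_x$ on a punctured disc around $0$.

For any $a\ge1$, the $j$th integral in \eqref{3.1} differs from its Taylor polynomial of degree $a-1$ at $0$ by $O(|q|^{cj^2}|\zeta/r_j|^a)$, both inside and outside its circle. These bounds are summable in $j$. So $u_jX$ has an asymptotic power series as $\zeta\to0$ in $D$, with invertible constant term.

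The same construction works at $\infty$. The two frames extend $V_x$ to a bundle on $\PP$, which has a global meromorphic frame. Multiplying it by a rational matrix with suitable finite Laurent expansions at $0$ and $\infty$ gives $\Psi_x$.
\end{proof}

\subsection{Matching}

Put $s_0=s_1-2$ and $s_{L+1}=s_L+2$. The circles
$$
\Gamma_l:\quad\rho(z)=\eta+N\lfloor k(s_l+s_{l+1})/(2N)\rfloor\qquad(0\le l\le L)
$$
divide $\PP$ into a disc $\Omega_0\ni\infty$, annuli $\Omega_1,\dots,\Omega_L$ and a disc $\Omega_{L+1}\ni0$. For $1\le l\le L$ set
$$
\omega_x=\zeta^{-\lfloor kv_x\rfloor}q^{-k\lfloor ky_x\rfloor},\qquad
\Xi_l=\bigoplus_x\omega_x\Psi_x,\qquad
\Xi_l^\pm=\bigoplus_x\omega_x\Phi_x^\pm\zeta^{\varepsilon^\pm},
$$
the sums being over the vertices at $s_l$. On the two discs set
$$
\Xi_0=\Xi_0^+=\bigl(z^{-m_i^\infty}q^{-k\lfloor ky_i^\infty\rfloor}\Phi_i^\infty\bigr)_i,\qquad
\Xi_{L+1}=\Xi_{L+1}^-=\bigl(z^{-m_i^0}q^{-k\lfloor ky_i^0\rfloor}\Phi_i^0\bigr)_i,
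$$
where $y_i^\infty$ and $y_i^0$ are the constant terms of the weights on $I_0$ and $I_L$.

We choose the exponents $\varepsilon^\pm$ as follows. On an edge $e$ from a vertex $x$ at $s_l$ to a vertex $x'$ at $s_{l+1}$, take $\varepsilon^-=0$ at $x'$, and at $x$
\begin{equation}\label{4.5}
\varepsilon^+=\lfloor kv_x\rfloor-\lfloor kv_{x'}\rfloor-\mu_e(c_{l+1}-c_l).
\end{equation}
For the column $\Phi_i^\infty$ take $\varepsilon^-=\lfloor kv_x\rfloor-m_i^\infty-dc_1$, and for $\Phi_i^0$ take $\varepsilon^+=\lfloor kv_x\rfloor-m_i^0$. By (B2) and (B3) all these integers are bounded. Take $\xi$ and $\Lambda$ as in Remark \ref{rem2.1}. Up to components of $b$, the exponents are then values $\epsilon(p)$ of integral linear forms vanishing at $\xi$.

If the edge $e$ reaches $x$, then along $e$
$$
k^2y_e(s)=k^2y_x+kv_x\rho(\zeta)-\tfrac12\mu_e\rho(\zeta)^2+O(k).
$$
Together with \eqref{4.3}, this shows that $\Xi_l^+$ and $\Xi_{l+1}^-$ are balanced on the part of $D$ with $s\in I_l$. The constant does not depend on $M'$.

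The bases $w^{(l)}$ and $w^{(l+1)}$ give two splittings of the flag on $I_l$. They differ by a fixed unipotent $H_l\in GL_n(\mathcal K)$. Apply \eqref{4.2} with $Nj=c_{l+1}-c_l$, where $c_0=c_{L+1}=0$. By the choice of $\varepsilon^\pm$ the powers of $\zeta$ cancel, and
\begin{equation}\label{4.6}
\Xi_l^+=H_l\,\Xi_{l+1}^-K_l\qquad(0\le l\le L)
\end{equation}
with $K_l$ independent of $z$.

Both frames are balanced on $\Gamma_l$, so $K_l^{\pm1}\ll e^{O(k)}$. For fixed $\varepsilon^\pm$, and up to the order of rows and columns, $K_l$ is a direct sum of blocks $q^{Q(p)+\ell(p)}C_e^{\,j}$. Here $Q$ is an integral quadratic form independent of $\varepsilon^\pm$ and $b$, and $\ell$ is an integral linear form. (Over $I_0$ and $I_L$ each column is a block.) The bound on $K_l^{\pm1}$ forces $Q(p)=O(k)$, that is, $Q(\xi)=0$. Consequently \emph{the entries of $K_l$ are rational functions of the sequences} \eqref{2.2}.

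\section{Inverse monodromy problem}\label{sc5}

Put $K^{(0)}=I$ and $K^{(l+1)}=K_lK^{(l)}$.

\begin{prop}\label{prop5.1}
Let $M>0$. The sphere can be cut along $O(k)$ circles $\rho(z)\in\eta+N\Z$, and a meromorphic matrix $\Xi$ defined on each part, with $\Xi=\Xi_0$ on $\Omega_0$, so that the following hold.

$(1)$ On the circles $\Xi$ is balanced with a constant independent of $M$, and $\Xi_{\inn}^{-1}\Xi_{\out}=I+O(e^{-Mk})$.

$(2)$ $\Xi$ is a holomorphic frame of $V_m$ except at finitely many points $z_*=q^{c_l}\zeta_*$ off the circles. It is balanced on $D$ outside any fixed neighbourhoods of the $\zeta_*$.

$(3)$ For a meromorphic germ $f$ at $z_*$, we have $\Xi f\in V_m$ if and only if
\begin{equation}\label{5.1}
\omega_*(\zeta)K^{(l)}f\in\mathfrak L_* .
\end{equation}
Here $\mathfrak L_*$ is a lattice at $\zeta_*$, and $\omega_*=\bigoplus_x\zeta^{-\lfloor kv_x\rfloor}$ if $\pi(\zeta_*)\in S$, while $\omega_*=I$ otherwise.

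The points $\zeta_*$ and the lattices $\mathfrak L_*$ depend on $k$ only through the integers $\epsilon(p)$.
\end{prop}

\begin{proof}
Choose $M'$ large, and then a large multiple $J$ of $N$. For $1\le l\le L$ cut $\Omega_l$ into the central annulus $|\rho(\zeta)-\eta|\le J$ and annuli $\mathcal R_j$. We take $J$ so large that on the $\mathcal R_j$ we have $V_m=\pi^*F_{s_l\pm0}$, every $\Psi_x$ is a holomorphic frame, and the error term of Lemma \ref{lem4.1} is at most $1/2$.

On $\mathcal R_j$ put $\Xi=U(q^{-Nj}\zeta)\,\Xi_lK^{(l)}$. Here $U$ is a fixed matrix on $\mathcal R_0$, unipotent for the grouping by vertices, which carries $\bigoplus_x\pi^*G_x^\pm$ onto $\pi^*F_{s_l\pm0}$. On $\Omega_l$ the weights belonging to different vertices differ by at least $c|s-s_l|$. Hence \eqref{4.1} gives $\|U-I\|_z\ll|q|^{cJk}$.

On the central annulus, in the variable $\zeta$, the bundle $V_m$ does not depend on $k$, because $c_l=k\alpha_j$ when $s_l=\alpha_j$. Let $\mathrm{gr}V_m$ be its graded bundle for the flag of $g_{s_l}$, embedded in $\mathcal M^n$ by $w^{(l)}$. Let $U$ be a fixed matrix, unipotent for the grouping by the values $y_x$, which carries $\mathrm{gr}V_m$ onto $V_m$. Put $\Xi=U\Xi_lK^{(l)}$. Here $\|U-I\|_z\ll|q|^{ck^2}$. Finally put $\Xi=\Xi_lK^{(l)}$ on the two discs.

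On $\Gamma_l$ we have $\|H_l-I\|_z\ll|q|^{ck^2}$, and the error term of Lemma \ref{lem4.1} is $O(|q|^{cM'k})$. By \eqref{4.6} all jumps are therefore
$$
I+O\bigl(e^{C_1k}(|q|^{cJk}+|q|^{cM'k})\bigr),
$$
where $c$, $C_1$ and the constant of balancedness on the circles do not depend on $J$ and $M'$. This proves (1). The points $\zeta_*$ are those of the central annuli where $\bigoplus\Psi_x$ is not a holomorphic frame of $\mathrm{gr}V_m$. As $\omega_x|q|^{k^2y_i(s)}=e^{O(k)}$ in modulus there, for the weights belonging to $x$, we get (2).

Put $\mathfrak L_*=(\bigoplus\Psi_x)^{-1}(\mathrm{gr}V_m)_{\zeta_*}$. Then $\Xi f\in V_m$ means $(\bigoplus\omega_x)K^{(l)}f\in\mathfrak L_*$. The lattice $\mathfrak L_*$ is a direct sum over the values $y_x$, so the factors $q^{-k\lfloor ky_x\rfloor}$ may be dropped. If $\pi(\zeta_*)\notin S$, it is a direct sum over the vertices, and the $\omega_x$ may be dropped altogether. This is (3).
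\end{proof}

The next step removes the singular points by elimination with pivoting. No genericity is needed for it.

\begin{prop}\label{prop5.2}
There is $m'\in\mathbb L$, differing from $m$ only in the components $m_i^\infty$ and by a bounded amount, such that $V_{m'}$ has a global frame balanced on $D$, with a constant independent of $k$.
\end{prop}

\begin{proof}
Take $M=1$ and remove the jumps of $\Xi$ by Lemma \ref{lem3.3}. Choose $B$ with $\mathfrak L_*\subset(\zeta-\zeta_*)^{-B}\O^n$ for all $\zeta_*$. Then
$$
Z=\Xi X\prod_{z_*}(z-z_*)^{-B}
$$
is a global frame of a bundle $V$ which differs from $V_m$ in two ways. Its exponents $m_i^\infty$ are shifted by a bounded amount, and at each $z_*$ it contains $V_m$ with bounded colength. Moreover $Z$ is balanced on $D$ away from the $\zeta_*$. We reduce the total colength by one while keeping these properties.

On $\Omega_0$ let $P$ be the matrix of $Z$ in the frame $\Xi_0$ formed with the current exponents. It is holomorphic and invertible, and $P^{\pm1}\ll e^{O(k)}$ on $\Gamma_0$, hence also at $\infty$. Replacing $Z$ by $ZP(\infty)^{-1}$, we may suppose that $P(\infty)=I$.

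If $V\ne V_m$ at $z_*$, there is a row vector $\psi\ne0$ such that $\psi f(z_*)=0$ whenever $Zf\in V_m$ at $z_*$. Choose $i$ with $|\psi_i|$ maximal. With $\mathbf e_i$ the $i$th unit vector, put
$$
\Pi=\mathbf e_i\psi/\psi_i,\qquad R=I-\Pi+(z-z_*)\Pi .
$$
The projection $\Pi$ has entries of modulus at most $1$. So $R^{\pm1}\ll e^{O(k)}$ away from $\zeta_*$, and $ZR$ is again balanced there. At $z_*$ we have $R\O^n=\{f\,|\,\psi f(z_*)=0\}$. At $\infty$ we have $PR\O^n=\O^n+z\mathbf e_i\O$, because $P(\infty)=I$. Thus $ZR$ is a frame of a bundle of the same kind, with the colength and $m_i^\infty$ both lowered by one.

After boundedly many steps we reach a frame $Z$ of some $V_{m'}$. This bundle is trivial, so $m'\in\mathbb L$. It remains to check balancedness near a point $\zeta_*\in D$. In a small disc around it $Z$ is holomorphic and invertible, and each $|q|^{k^2y_i(s)}$ varies by a factor $e^{O(k)}$. The bounds hold on the boundary of this disc, as we may enlarge $D$. The maximum principle, applied to the entries of $Z^{\pm1}$ in the basis $w^{(l)}$, extends them inside.
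\end{proof}

For such a frame $Z$, the matrix $A_{m'}=Z(qz)^{-1}Z(z)$ is $O(e^{O(k)})$ on the circle $\rho(z)=\eta$, since the norms at $z$ and $qz$ differ by factors $e^{O(k)}$. Hence
\begin{equation}\label{5.2}
\text{the coefficients of $A_{m'}$ are at most $e^{O(k)}$.}
\end{equation}
Condition (A2) yields a converse.

\begin{prop}\label{prop5.3}
Let $Z'$ be a frame of $V_m$ for which the coefficients of $A_m$ are at most $e^{Ck}$. Then a scalar multiple of $Z'$ is balanced on $D$, with a constant independent of $k$ and $Z'$.
\end{prop}

\begin{proof}
Take $m'$ and $Z$ from Proposition \ref{prop5.2}. The matrix $R=Z^{-1}Z'$ is a polynomial of bounded degree with constant determinant, and
$$
R(qz)A_m(z)=A_{m'}(z)R(z).
$$
Scale $Z'$ so that the largest coefficient of $R$ has modulus $1$. It suffices to show that $|\det R|\ge e^{-C'k}$. Suppose on the contrary that $k^{-1}\ln|\det R|\to-\infty$ along a sequence with $k\to\infty$.

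Fix a non-principal ultrafilter on this sequence. Consider the ring of complex sequences of size at most $e^{O(k)}$, and the ideal of those which, for every $M$, are at most $e^{-Mk}$ on some set of the ultrafilter. The quotient is a field $\mathbb K\supset\C$. By \eqref{5.2} the relation above holds over $\mathbb K$, where $R\ne0$ and $\det R=0$. So the image of $R$ is a subspace of $\mathbb K(z)^n$ of dimension $r$, $0<r<n$, which $A_{m'}(z)$ maps into its shift under $z\mapsto qz$.

Choose $H\in GL_n(\mathbb K[z])$ whose first $r$ columns span this subspace, and let $v$ be their exterior product. Then $H(qz)^{-1}A_{m'}(z)H(z)$ is a block triangular polynomial matrix. The determinant $\varphi$ of its first block divides $\det A_{m'}$, and
$$
\bigl(\textstyle\bigwedge^rA_{m'}(z)\bigr)v(z)=\varphi(z)v(qz),\qquad v(0)\ne0 .
$$
At $z=0$ this shows that $\varphi(0)$ is a product of $r$ eigenvalues of $A_{m'}(0)$. At $z=\infty$ it shows that $\deg\varphi=rd$, and that the leading coefficient of $q^{\deg v}\varphi$ is a product of $r$ eigenvalues of the leading coefficient of $A_{m'}$. Hence $uq^{n_k}=1$ in $\mathbb K$ for some integers $n_k$, where
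$$
u=(-1)^{rd}\prod_{I'}\kappa_i\prod_ja_j^{\nu_j'}\Big/\prod_I\theta_i .
$$
By (A2), $u\notin q^{\Z}$. So $|uq^{n_k}-1|$ is bounded away from zero, a contradiction.
\end{proof}

\section{Proofs of the main results}\label{sc6}

A Boutroux path exists by Proposition \ref{prop7.3} below.

\subsection{Proofs of Theorems \ref{thm2.1} and \ref{thm2.2}}

Assertion (1) of Theorem \ref{thm2.2} is \eqref{5.2} for $m=k\u$, and assertion (2) is Proposition \ref{prop5.3}. Both hold for any Boutroux path.

Let $g$ and $\tilde g$ be two Boutroux paths, and apply (2) to both along one sequence of tame points. Fix $w\in W\setminus\{0\}$ and $s$, and take $z$ over a fixed general point of $E$ with $|\rho(z)-ks|\le1$. Computing $|Y_m(z)w(z)|$ in two ways gives
$$
k^2\bigl(g_s(w)-\tilde g_s(w)\bigr)=t_k+O(k),
$$
where $t_k$ does not depend on $(s,w)$. Hence $g-\tilde g$ is constant.

Now fix the flags and the bases of a normalised path, and the positions of the $\alpha_j$ among its break points. Conditions (B1)--(B3) and the normalisation become finitely many semialgebraic conditions over $\mathbb Q$ on the $s_l$ and on the coefficients of the weights. They have a real solution, and therefore a real algebraic one. By uniqueness it describes the same path. \qed

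\subsection{Proof of Theorem \ref{thm2.3}}

Use the algebraic path, and let $m$ be $C$-tame. By Proposition \ref{prop5.3}, $V_m$ has a balanced frame $Z$. Take $\Xi$ from Proposition \ref{prop5.1}, with a large $M_1$ in place of $M$, and put $P=\Xi^{-1}Z$. As before we may normalise $Z$ by $P(\infty)=I$. On the circles $P^{\pm1}\ll e^{C_2k}$, with $C_2$ independent of $M_1$. Hence
$$
P_{\inn}^{-1}P_{\out}=I+O(e^{(2C_2-M_1)k}).
$$
By Lemma \ref{lem3.3} there is $X=I+O(ke^{(2C_2-M_1)k})$ such that $P^\circ=PX$ has no jumps. So $P^\circ$ is a rational matrix, and $P^\circ(\infty)=I$.

Let $\mathcal V$ be the sheaf of meromorphic vectors on $\PP$ which are holomorphic off the points $z_*$ and satisfy \eqref{5.1} there. Since $\Xi P^\circ=ZX$ is everywhere a frame of $V_m$, the matrix $P^\circ$ is a global frame of $\mathcal V$. Let $\mathcal E$ be the space of rational vectors with poles only at the $z_*$, of order at most $B$, where $\mathfrak L_*\subset(\zeta-\zeta_*)^{-B}\O^n$. As $\mathcal V$ is trivial, the map
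\begin{equation}\label{6.1}
\mathcal E\to\C^n\oplus\bigoplus_{z_*}\frac{(\zeta-\zeta_*)^{-B}\O^n}{\mathfrak L_*},
\qquad f\mapsto\bigl(f(\infty),\,(\omega_*K^{(l)}f)_{z_*}\bigr)
\end{equation}
is bijective. The columns of $P^\circ$ are the preimages of $(\mathbf e_i,0)$.

Write \eqref{6.1} using the functions $1$ and $(\zeta_l-\zeta_*)^{-a}$ in $\mathcal E$, and fixed bases of the quotients. Its entries are formed from the numbers $q^{c_l}$, the entries of the $K_l$, and Taylor coefficients of $\zeta^{-\lfloor kv_x\rfloor}$ at points of $\pi^{-1}(S)$. All of these are rational in the sequences \eqref{2.2}. By Cramer's rule, so are the coefficients of $P^\circ$.

By \eqref{2.1}, near $\infty$,
$$
A_m(z)=P(qz)^{-1}\,\mathrm{diag}\bigl(q^{m_i^\infty}\kappa_iz^d\bigr)\,P(z).
$$
Let $\mathcal A$ be the polynomial part at $\infty$ of the same expression with $P^\circ$ in place of $P$. Only the first $d+1$ Taylor coefficients at $\infty$ are involved. Cauchy's estimates on $\Omega_0$ give $A_m-\mathcal A\ll e^{(C_3-M_1)k}$, with $C_3$ independent of $M_1$. It remains to take $M_1\ge M+C_3$. \qed

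\subsection{The systems of rank two}

For $n=2$ write the weights as $\bar y\pm y$ with $y\ge0$. The mean $\bar y$ is determined by $2\bar y''=-\deg F_s$ and (B3). Where $y>0$ the flag is a line $\mathcal L$, and (B2) reads
\begin{equation}\label{6.2}
y''=\mu(F_s)-\deg_{F_s}\mathcal L .
\end{equation}
Where $y\equiv0$, it requires $F_s$ to be semistable.

\begin{proof}[Proof of Corollary \ref{cor2.4}]
The hypotheses give (A1) and (A2). Let $\mathcal L$ be the eigenline at $\infty$ with $\gamma_i=-1$. By Lemma \ref{lem3.2}, $\delta=-\deg_{F^0}\mathcal L\in\{1,2,3\}$. Put
$$
y=\frac1{2\delta}-s\quad(s\le0),\qquad
y=\frac\delta2\Bigl(s-\frac1\delta\Bigr)^2\quad\Bigl(0\le s\le\frac1\delta\Bigr),\qquad
y=0\quad\Bigl(s\ge\frac1\delta\Bigr).
$$
This defines a Boutroux path, so $\xi$ is rational and Remark \ref{rem2.2} applies. The offsets in Theorem \ref{thm2.2} (1) satisfy $b_1^\infty+b_2^\infty=0$. They are thus multiples of $\u$, which gives the bounded gaps.
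\end{proof}

\begin{proof}[Proof of Proposition \ref{prop2.5}]
Take six general points $\pi(a_j)$, and put $F_1=\mathcal L\oplus\mathcal L'$ with line bundles of degrees $-1$ and $-2$. Define $F^\infty\subset F_1$ by elementary modifications in general directions at the first three points. In the same way define $F_3\supset F_1$ by modifications at the next two, and $F^0\supset F_3$ by one at the last.

By Atiyah's classification \cite{At}, each of the two chains starting at $F_1$ passes through a sum of two non-isomorphic line bundles of equal degree, then a stable bundle, and then again such a sum. The last sum varies with the last direction, since every line bundle of degree $e$ embeds in a stable bundle of rank two and degree $2e+1$. So (A1) and (A2) hold for general choices. By Birkhoff's solution of the inverse problem \cite{Bi}, the pair $F^\infty\subset F^0$ comes from a system \eqref{1.1}.

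The degrees of $\mathcal L$ in $F^\infty$, $F_1$, $F_3$ are $-4$, $-1$, $-1$. So the right side of \eqref{6.2} equals $1$ for $s<0$, $-\frac12$ for $0<s<2$, and $\frac12$ for $2<s<4$. For $0<a<1$ define $y$ by
$$
\tfrac12(s+a)^2,\qquad \tfrac12a^2+as-\tfrac14s^2,\qquad \tfrac14(s-4+2a)^2
$$
on $[-a,0]$, $[0,2]$, $[2,4-2a]$ respectively, and by $y=0$ elsewhere. The derivatives match at all junctions. The values match at $s=2$ if and only if $a^2-8a+4=0$, which is the Boutroux equation of this example. Its root $a=4-2\sqrt3$ gives the asserted path.
\end{proof}

\section{Boutroux equations}\label{sc7}

We obtain a Boutroux path by minimising a convex action.

\subsection{The space of filtrations}

Any two filtrations have a common splitting basis. The Euclidean distance between their weight vectors in such a basis defines a metric $\mathrm d$. The space of filtrations is the product of $\R$ (the mean weight) and the space $\mathcal F$ of filtrations of mean zero. The latter is the Euclidean cone over the spherical building of $W$. It is a complete CAT$(0)$ space \cite[II.3.14, II.10A.4]{BH}, whose geodesics are linear in a common splitting basis. Put $|g|=\mathrm d(g,0)$.

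For a bundle $F$ with generic fibre $W$ let $\deg_Fg=\sum_yy\deg\mathrm{gr}^yF$. If $g\in\mathcal F$ has weights $y_1\ge\dots\ge y_n$ in a splitting basis whose first $j$ vectors span $W_j$, then
\begin{equation}\label{7.1}
\deg_Fg=\sum_{j<n}(y_j-y_{j+1})\bigl(\deg_FW_j-j\mu(F)\bigr).
\end{equation}
We use four standard properties (cf.\ \cite{Co}).

(F1) If $y_j-y_{j+1}=\Delta>0$, then $W_j$ belongs to the flag of every filtration within distance less than $\Delta/2$ of $g$. Near $g$ the space of filtrations is the product of those of $W_j$ and $W/W_j$, and $\deg_F$ is additive. This is seen in a common basis.

(F2) On $\mathcal F$ we have $\deg_Fg\le h_F|g|$, where $h_F$ is the norm of the Harder--Narasimhan filtration with weights $\mu(\mathrm{gr})-\mu(F)$. Equality holds for the nonnegative multiples of this filtration, and $h_F=0$ if and only if $F$ is semistable. This follows from \eqref{7.1} and the Cauchy--Schwarz inequality.

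(F3) The function $\deg_F$ is concave, since in a splitting basis it is the piecewise linear extension \eqref{7.1} of a supermodular set function. It is upper semicontinuous, by (F1) and by (F2) applied to the graded pieces.

(F4) For $\mathfrak b\in\mathcal F$ let $\langle g,\mathfrak b\rangle$ be the scalar product of the weight vectors in a common basis. This is $-|\mathfrak b|$ times a Busemann function of $g$, so it is concave and $|\mathfrak b|$-Lipschitz.

For a path with metric speed $|\dot g|$, consider the action
\begin{equation}\label{7.2}
\int\bigl(\tfrac12|\dot g_s|^2-\deg_{F_s}g_s\bigr)ds .
\end{equation}
Its first term is the supremum over partitions of the sums $\frac12\sum\mathrm d(g_{t_i},g_{t_{i+1}})^2/(t_{i+1}-t_i)$. So on a compact interval the action is convex under pointwise geodesic interpolation, and lower semicontinuous under uniform convergence. The mean weight and the part in $\mathcal F$ contribute separately.

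Call a path \emph{minimal} on an open interval if, on every compact subinterval, its action is finite and least among paths with the same ends. By convexity it is enough to compare with uniformly close paths. Call it \emph{regular} if it satisfies (B1) and (B2) with a locally finite set of break points.

\subsection{Regularity}

For a regular path in $\mathcal F$ let $\sigma_j(s)\ge0$ be the sum of the $j$ largest of the derivatives $y_i'(s)$. It is piecewise linear with slopes in $N^{-1}\Z$.

\begin{lem}\label{lem7.1}
On an interval where $F_s=F$ is constant, every $\sigma_j$ is convex.
\end{lem}

\begin{proof}
Consider a break point, with a basis as in (B1). Suppose first that exactly $j$ derivatives there exceed some number $v$. In each graded piece of $F$ at the break point, let $W'$ and $W''$ be spanned by the basis vectors with derivative $>v$ and $\le v$. To the right $W'$ has the greater weights, and to the left $W''$ has.

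By (B2), and apart from a common constant, this piece contributes to the right slope of $\sigma_j$ minus the degree of the subbundle on $W'$. To the left slope it contributes minus the degree of the quotient by $W''$. The subbundle injects into this quotient, which has the same rank. So the right slope is at least the left one.

Between two consecutive such values of $j$, the right slope is a concave function of $j$ and the left slope a convex one. The inequality therefore holds for all $j$.
\end{proof}

\begin{lem}\label{lem7.2}
A minimal path is regular.
\end{lem}

\begin{proof}
Suppose that (B2) holds on both sides of a point. Choose a basis splitting both flags. In this basis the degree functions are Lipschitz in the weights. If the weight vector had a corner, replacing it by a chord over an interval of length $\delta$ would lower the first term of \eqref{7.2} by $c\delta$ and change the second by $O(\delta^2)$. So (B1) holds at this point.

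It thus suffices to prove the following claim and its mirror image, for an arbitrary fixed bundle $F$: \emph{if $g$ is continuous on $[0,\delta_0)$ and minimal on $(0,\delta_0)$, then $(\mathrm B2)$ holds on some $(0,\delta)$.} We use induction on the rank. In rank one, and likewise for the mean weight, this is the Euler equation. So let $g_s\in\mathcal F$, with ordered weights $y_1\ge\dots\ge y_n$.

{\bf (i)} Suppose that $y_j>y_{j+1}$ throughout some $(0,\delta)$. By (F1) the space $W_j$ is constant there, and the induced paths on $W_j$ and $W/W_j$ are minimal. They extend continuously to $0$, and the claim follows by induction. This covers the case $g_0\ne0$. It also shows that $g$ is regular wherever it does not vanish. From now on let $g_0=0$.

{\bf (ii)} Let $t<t'$ be zeros of $g$ in $(0,\delta_0)$, and put $r=|g|$. By (F2) the action on $[t,t']$ is at least $\int(\frac12\dot r^2-h_Fr)ds$. The minimum of this scalar integral is attained only at $r=\frac12h_F(s-t)(t'-s)$, and it is the action of a path along the Harder--Narasimhan ray. Hence $|g|$ is this function. If zeros accumulate at $0$, it follows that $h_F=0$ and $g\equiv0$ near $0$, and the claim holds. So we may assume that $g$ has no zeros on $(0,\delta)$, and is regular there.

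{\bf (iii)} Put $\tau_j=y_1+\dots+y_j$. Degrees of subbundles of $F$ are bounded above, so $\tau_j''\ge-C$ between break points. The corners of $\tau_j$ are convex, because it is locally a maximum of $C^1$ functions. Since $\tau_j\ge0=\tau_j(0)$, the derivative $\tau_j'$ has a finite limit at $0$. If one of these limits is nonzero, we are in case (i).

Otherwise all derivatives of the weights tend to $0$, and so does every $\sigma_j$. By Lemma \ref{lem7.1} the slopes of $\sigma_j$ are then nonnegative and nondecreasing. They lie in $N^{-1}\Z$, so $\sigma_j$ is linear near $0$. Hence every weight is a constant multiple of $s^2$ near $0$. The flag is then constant by (F1), and (B2) holds.
\end{proof}

\subsection{Existence}

\begin{prop}\label{prop7.3}
There exists a Boutroux path.
\end{prop}

\begin{proof}
Let $\bar\beta$ and $\bar\gamma$ be the means of the $\beta_i$ and $\gamma_i$. Define the mean weight by $n\bar y''=-\deg F_s$, with $\bar y'=\bar\beta$ for large $s$. Since $\u\in\mathbb L$, we have $\bar y'=\bar\gamma+ds$ for large $-s$. It remains to find the part in $\mathcal F$.

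Let $\mathfrak b\in\mathcal F$ have the weights $\beta_i-\bar\beta$ on the eigenlines at $0$, and let $\mathfrak c\in\mathcal F$ have the weights $\bar\gamma-\gamma_i$ on those at $\infty$. For $t\ge t_1=\max|\alpha_j|+1$ put
$$
\mathcal S_t(g)=\int_{-t}^t\bigl(\tfrac12|\dot g_s|^2-\deg_{F_s}g_s\bigr)ds
-\langle g_t,\mathfrak b\rangle-\langle g_{-t},\mathfrak c\rangle+\tfrac t2\bigl(|\mathfrak b|^2+|\mathfrak c|^2\bigr).
$$
By (F4) and the semistability of $F^0$, the right end contributes to $d\mathcal S_t/dt$ the quantity
\begin{equation}\label{7.3}
\tfrac12|\dot g_t|^2-\frac d{dt}\langle g_t,\mathfrak b\rangle+\tfrac12|\mathfrak b|^2-\deg_{F^0}g_t
\ \ge\ \tfrac12\bigl(|\dot g_t|-|\mathfrak b|\bigr)^2 .
\end{equation}
The left end is similar. So $\mathcal S_t$ increases to a functional $\mathcal S$, which is convex and lower semicontinuous under locally uniform convergence. It has a finite value $\mathcal S^*$ on the path equal to $0$ on $[-t_1,t_1]$, to $(s-t_1)\mathfrak b$ on the right and to $(-s-t_1)\mathfrak c$ on the left.

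We show that $|g_0|$ is bounded on the set $\mathcal P=\{\mathcal S\le\mathcal S^*\}$. Put $r=|g_0|$ and $\Delta=\max_{|s|\le t}\mathrm d(g_s,g_0)$. Then
$$
\mathcal S_t(g)\ge\frac{\Delta^2}{2t}-C(r+\Delta)-\int_{t_1<|s|<t}\deg_{F_s}g_s\,ds,
$$
where $C$ does not depend on $t$ and the integrand is nonpositive. Some gap between consecutive weights of $g_0$ is at least $cr$. If $\Delta\le cr/4$, the corresponding subspace lies in the flag of every $g_s$ with $|s|\le t$, with a gap at least $cr/2$. By \eqref{7.1} and Lemma \ref{lem3.2} the integral is then at most $-(t-t_1)cr/2$. For a fixed large $t$ this bounds $r$. If $\Delta>cr/4$, the quadratic term bounds $\Delta$, and hence $r$.

Together with \eqref{7.3}, these estimates show that the paths in $\mathcal P$ have locally uniformly bounded energy and satisfy $|g_s|\ll1+|s|$. Give $\mathcal P$ the metric $(\int\mathrm d(g_s,\tilde g_s)^2e^{-|s|}ds)^{1/2}$. By equicontinuity, Cauchy sequences converge locally uniformly. So $\mathcal P$ is a bounded complete CAT$(0)$ space. In such a space a decreasing sequence of nonempty closed convex sets has a common point \cite[Chapter 2]{Ba}. Hence $\mathcal S$ has a minimiser $g$, which is regular by Lemma \ref{lem7.2}.

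Finally consider $s>t_1$. By \eqref{7.3} the speed is bounded along some sequence $s\to\infty$. Each $\sigma_j$ is nonnegative and convex with slopes in $N^{-1}\Z$, so it is eventually constant. Thus the weights are eventually linear, the flag is eventually constant, and its graded pieces have degree $0$ in $F^0$. The members of the flag are then sums of eigenlines, so the eigenlines split $g_s$. The left side of \eqref{7.3} becomes the constant $\frac12\sum(y_i'-\beta_i+\bar\beta)^2$, which vanishes because $\mathcal S(g)<\infty$. The other end is treated in the same way. Hence there are finitely many break points, and $g+\bar y$ satisfies (B1)--(B3).
\end{proof}

\begin{thebibliography}{99}

\bibitem{At} M.~F.~{\sc Atiyah}, Vector bundles over an elliptic curve, Proc.\ London Math.\ Soc.\ (3) {\bf 7} (1957), 414--452.

\bibitem{Ba} M.~{\sc Ba\v c\'ak}, {\it Convex Analysis and Optimization in Hadamard Spaces}, De Gruyter, Berlin, 2014.

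\bibitem{BG} V.~{\sc Baranovsky} and V.~{\sc Ginzburg}, Conjugacy classes in loop groups and $G$-bundles on elliptic curves, Internat.\ Math.\ Res.\ Notices (1996), no.~15, 733--751.

\bibitem{Bi} G.~D.~{\sc Birkhoff}, The generalized Riemann problem for linear differential equations and the allied problems for linear difference and $q$-difference equations, Proc.\ Amer.\ Acad.\ Arts Sci.\ {\bf 49} (1913), 521--568.

\bibitem{Bo} P.~{\sc Boutroux}, Recherches sur les transcendantes de M.~Painlev\'e et l'\'etude asymptotique des \'equations diff\'erentielles du second ordre, Ann.\ Sci.\ \'Ecole Norm.\ Sup.\ (3) {\bf 30} (1913), 255--375.

\bibitem{BH} M.~R.~{\sc Bridson} and A.~{\sc Haefliger}, {\it Metric Spaces of Non-Positive Curvature}, Springer, Berlin, 1999.

\bibitem{Co} C.~{\sc Cornut}, On Harder--Narasimhan filtrations and their compatibility with tensor products, Confluentes Math.\ {\bf 10} (2018), no.~2, 3--49.

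\bibitem{DZ} P.~{\sc Deift} and X.~{\sc Zhou}, A steepest descent method for oscillatory Riemann--Hilbert problems. Asymptotics for the MKdV equation, Ann.\ of Math.\ (2) {\bf 137} (1993), 295--368.

\bibitem{Ga} P.~{\sc Gavrylenko}, Riemann--Hilbert problems, Fredholm determinants, explicit combinatorial expansions, and connection formulas for the general $q$-Painlev\'e III$_3$ tau functions, arXiv:2501.01419.

\bibitem{JS} M.~{\sc Jimbo} and H.~{\sc Sakai}, A $q$-analog of the sixth Painlev\'e equation, Lett.\ Math.\ Phys.\ {\bf 38} (1996), 145--154.

\bibitem{JR} N.~{\sc Joshi} and P.~{\sc Roffelsen}, On the Riemann--Hilbert problem for a $q$-difference Painlev\'e equation, arXiv:1911.05854.

\bibitem{Ka} A.~A.~{\sc Kapaev}, Global asymptotics of the fourth Painlev\'e transcendent, Steklov Math.\ Inst.\ and IUPUI, Preprint 96-06, 1996.

\bibitem{KNPS} L.~{\sc Katzarkov}, A.~{\sc Noll}, P.~{\sc Pandit} and C.~{\sc Simpson}, Harmonic maps to buildings and singular perturbation theory, arXiv:1311.7101.

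\bibitem{Ki} A.~V.~{\sc Kitaev}, Elliptic asymptotics of the first and second Painlev\'e transcendents, Russian Math.\ Surveys {\bf 49} (1994), 81--150.

\bibitem{LTX} J.~{\sc Lin}, Q.~{\sc Tang} and X.~{\sc Xu}, Monodromy and isomonodromy for linear $q$-difference systems with coefficient matrix $Ax+B$, arXiv:2608.29520.

\bibitem{Ma} Y.~{\sc Ma}, Isomonodromic deformations for linear $q$-difference systems of degree one, arXiv:2609.02952.

\bibitem{Man} T.~{\sc Mano}, Asymptotic behaviour around a boundary point of the $q$-Painlev\'e VI equation and its connection problem, Nonlinearity {\bf 23} (2010), 1585--1608.

\bibitem{Mo} T.~{\sc Mochizuki}, Doubly periodic monopoles and $q$-difference modules, arXiv:1902.03551.

\bibitem{ORS} Y.~{\sc Ohyama}, J.-P.~{\sc Ramis} and J.~{\sc Sauloy}, The space of monodromy data for the Jimbo--Sakai family of $q$-difference equations, arXiv:2005.10122.

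\bibitem{Ro} P.~{\sc Roffelsen}, On $q$-Painlev\'e VI and the geometry of Segre surfaces, arXiv:2305.17912.

\bibitem{Sa} H.~{\sc Sakai}, A $q$-analog of the Garnier system, Funkcial.\ Ekvac.\ {\bf 48} (2005), 273--297.

\bibitem{Sau} J.~{\sc Sauloy}, Syst\`emes aux $q$-diff\'erences singuliers r\'eguliers: classification, matrice de connexion et monodromie, Ann.\ Inst.\ Fourier {\bf 50} (2000), 1021--1071.

\bibitem{Sh} S.~{\sc Shimomura}, Kapaev's global asymptotics of the fourth Painlev\'e transcendents. Elliptic asymptotics, arXiv preprint, October 2024.

\bibitem{Sym} {\it A connection formula for a symmetric solution of $q$-Painlev\'e IV by isomonodromic deformation}, arXiv:2612.48665.

\end{thebibliography}
\end{document}
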